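\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,slashed}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Sh}{\mathcal N}
\newcommand{\Mach}{\mathcal M}
\newcommand{\dist}{\mathsf d}
\newcommand{\sg}{\mathsf g}
\newcommand{\sa}{\mathsf a}
\newcommand{\sk}{\mathsf k}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\ang}{\slashed{\nabla}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Steady transonic accretion onto Kerr black holes of arbitrary spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct steady, shock-free, transonic solutions to the relativistic Euler
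equations on Kerr spacetimes, for every spin $|a|\le M$. The fluid is an
isentropic polytropic gas with $1<\gamma<5/3$ that is cold far from the black
hole. We treat two classes of flows: \textbf{i)} irrotational flows that start
from rest at infinity, which are the Kerr counterparts of the spherical
solutions of Bondi and Michel; and \textbf{ii)} rotational flows without
symmetry that enter through a distant sphere with prescribed energy and
tangential momentum. The specific angular momentum may be as large as a fixed
multiple of $M$, which is the optimal order. The solutions are regular across the
future event horizon, they are locally unique, and to leading order they accrete
at Bondi's rate, whatever the spin. In class \textbf{ii)}, the coupling of an
equation of mixed type to the transport of vorticity appears to lose a
derivative, on a region whose inner boundary carries no boundary condition. We
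recover that derivative with a steady version of the localized integral
identities of Abbrescia and Speck.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The steady inflow of gas onto a gravitating body is a basic problem of
astrophysical fluid mechanics. Bondi \cite{Bo} solved it in spherical symmetry
for Newtonian gravity, and Michel \cite{Mi} solved it for a Schwarzschild black
hole. In both solutions the gas starts from rest at infinity and passes smoothly
through the speed of sound, and this passage fixes the accretion rate. When the
black hole rotates, the problem no longer reduces to algebraic relations. It
becomes a quasilinear system that changes from elliptic to hyperbolic type across
an unknown surface. Petrich, Shapiro and Teukolsky \cite{PST} solved it for an
irrotational stiff fluid, whose sound speed equals the speed of light and whose
equation is linear. For a gas with a subluminal sound speed there are formal
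expansions and simulations, but to our knowledge the existence of a steady
transonic flow onto a rotating black hole has not been proved for any nonzero
spin.

In this paper, we solve this problem for cold gas. Informally, our results are as
follows; see Theorem~\ref{T:MAIN} for the precise statement.
\begin{quote}
Every Kerr black hole, including the extremal ones, admits a steady transonic
accretion flow of a sufficiently cold polytropic gas at rest at infinity. If
instead the gas enters through a sphere outside the sonic radius, then such a
flow exists for all small inflow data, with no assumption of symmetry or
irrotationality. The flows resemble Bondi's solution near the sonic surface and
geodesic free fall near the horizon.
\end{quote}
We highlight three features.
\begin{itemize}
\item (\textbf{Spin}). We do not perturb in $a/M$. The small parameter is the
temperature of the ambient gas.
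\item (\textbf{Vorticity}). The inflow may carry vorticity in every direction,
and its Bernoulli function may vary from one streamline to another.
\item (\textbf{Size of the data}). The admissible angular momentum is uniform in
the temperature when measured in units of $M$, and its order cannot be improved;
see Remark~\ref{R:SHARP}.
\end{itemize}

\subsection{Basic notation and the equations}
\subsubsection{Basic notation}
For $x\in\mathbb R^3$ we set $r=|x|$ and $\omega=x/r$, and $(\vartheta,\phi)$ are
the polar angles. $S_r$ is the sphere of radius $r$, $\nabla$ is the Cartesian
gradient, and $\ang$ is its part tangent to $S_r$. For $0<r_1<R\le\infty$ we put
\[
\Sh=\{r_1<r<R\},\qquad
\|g\|_{k,\nu}=\sum_{j\le k}\|r^{j+\nu}\nabla^jg\|_{L^2(\Sh)},\qquad
\|g\|_k=\|g\|_{k,0}.
\]
These are the usual Sobolev norms when $R<\infty$. The constants in $\lesssim$ and
$O(\cdot)$ depend only on $r_1$, $R$, the adiabatic exponent $\gamma$, and an
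integer $m\ge5$.

\subsubsection{The Kerr metric}
Let $|a|\le M$, $\Sigma=r^2+a^2\cos^2\vartheta$ and $\Xi=r^2-2Mr+a^2$. For $r>2M$,
the Kerr metric in Boyer--Lindquist coordinates is
$\mathbf g=-N^2(dt+\mathbf a)^2+\sg$, where
\[
N^2=1-\frac{2Mr}{\Sigma},\qquad
\mathbf a=\frac{2Mar\sin^2\vartheta}{\Sigma N^2}\,d\phi,\qquad
\sg=\frac\Sigma\Xi\,dr^2+\Sigma\,d\vartheta^2+\frac{\Xi\sin^2\vartheta}{N^2}\,d\phi^2 .
\]
Near the black hole we use Doran's coordinates \cite{Do}, defined by
\begin{equation}\label{E:CHANGE}
d\tilde t=dt+\frac{\sqrt{2Mr(r^2+a^2)}}{\Xi}\,dr,\qquad
d\tilde\phi=d\phi+\frac{a\sqrt{2Mr}}{\Xi\sqrt{r^2+a^2}}\,dr .
\end{equation}
In these coordinates,
\begin{equation}\label{E:DORAN}
\mathbf g=-d\tilde t^{\,2}
+\Big(\sqrt{\tfrac{\Sigma}{r^2+a^2}}\,dr
+\sqrt{\tfrac{2Mr}{\Sigma}}\,(d\tilde t-a\sin^2\vartheta\,d\tilde\phi)\Big)^2
+\Sigma\,d\vartheta^2+(r^2+a^2)\sin^2\vartheta\,d\tilde\phi^2 .
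\end{equation}
This metric is smooth for $r>0$, in particular across the future event horizon
$r=M+\sqrt{M^2-a^2}$. The future unit normal $\mathbf T$ to the level sets of
$\tilde t$ is geodesic. It describes free fall from rest at infinity.

\subsubsection{The fluid}
Let $n>0$ be the particle density and $u$ the unit future-directed four-velocity.
The pressure is $Kn^\gamma$ with $1<\gamma<5/3$. The enthalpy is
$h=1+\frac{\gamma K}{\gamma-1}n^{\gamma-1}$, and the sound speed $c$ is given by
$c^2=(\gamma-1)(1-1/h)$. The relativistic Euler equations are
\begin{equation}\label{E:EULER}
\dive_{\mathbf g}(nu)=0,\qquad \iota_u\,d(hu_\flat)=0 .
\end{equation}
A solution is \emph{steady} if it is invariant under $\partial_t$, and
\emph{irrotational} if $d(hu_\flat)=0$. It is \emph{subsonic}, \emph{sonic} or
\emph{supersonic} at a point according as $\partial_t$ is timelike, null or
spacelike for the acoustical metric $\mathbf g+(1-c^2)u_\flat\otimes u_\flat$.

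We fix an ambient density $n_\infty$ and set $\eps=h(n_\infty)-1$. Thus the gas is
cold when $\eps$ is small. \emph{We choose the unit of length so that $M=\eps$.}
For a steady flow, we define functions $H,B$ and a spatial one-form $V$ by
\begin{equation}\label{E:VARS}
h=1+\eps H,\qquad hu_\flat=-(1+\eps B)\,dt+\sqrt\eps\,V .
\end{equation}
Bondi's solution, recalled in Lemma~\ref{L:BONDI}, is $B=1$,
$V=\bar V:=-q(r)\,dr$. Its mass flux is $4\pi\Lambda$ and its sonic radius is $r_s$,
where
\[
r_s=\frac{\kappa}{\gamma-1},\qquad \kappa=\frac{5-3\gamma}{4}\in\Big(0,\frac12\Big).
\]

\subsubsection{The boundary conditions}
If $R<\infty$, we prescribe a function $B_0$ and a one-form $V_0$ on
$S_R\simeq\mathbb S^2$. With $i:S_R\to\mathbb R^3$ the inclusion, we require
\begin{equation}\label{E:BC}
B=B_0,\qquad i^*V=V_0\qquad\text{on }S_R,
\end{equation}
and we set $\delta=\|B_0-1\|_{C^{m+1}}+\|V_0\|_{C^{m+1}}$. If $R=\infty$, we set
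$\delta=0$ and require
\begin{equation}\label{E:BCINF}
B\equiv1,\qquad dV=0,\qquad V\to0\ \text{ as }r\to\infty .
\end{equation}
This says that the flow is irrotational and at rest at infinity, with density
$n_\infty$. In neither case is the accretion rate prescribed.

\subsection{Statement of the main results}
\begin{theorem}[Steady transonic accretion onto Kerr black holes]\label{T:MAIN}
Fix $\gamma\in(1,5/3)$, an integer $m\ge5$, and $R\in(r_s,\infty]$. There are
$r_1\in(0,r_s)$ and $\eps_0,\delta_0,\eta_0>0$ such that the following holds
whenever
\[
0<\eps\le\eps_0,\qquad |a|\le M,\qquad \delta\le\delta_0\sqrt\eps .
\]
The equations \eqref{E:EULER} have a steady solution of class $C^{m-3}$, with
$n>0$, on the region $M/2\le r\le R$ of \eqref{E:DORAN}. It satisfies \eqref{E:BC}
if $R<\infty$ and \eqref{E:BCINF} if $R=\infty$. Moreover:
\begin{enumerate}
\item \textbf{(Transonic structure).} The sonic points form a graph
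$r=r_s+O(\eps+\delta)$ over $\mathbb S^2$. The flow is subsonic outside this graph
and supersonic inside it.
\item \textbf{(The Bondi region).} We have
$\|V-\bar V\|_m+\|B-1\|_m\lesssim\eps+\delta$. The particle accretion rate is
$4\pi\Lambda n_\infty M^2\eps^{-3/2}\,(1+O(\eps+\delta))$.
\item \textbf{(The plunge region).} For $M/2\le r\le r_1$, the speed of $u$
relative to $\mathbf T$ is $O(\eps^\kappa+\delta\eps^{-1/2})$.
\item \textbf{(Local uniqueness).} No other steady $C^1$ solution on the same
region satisfies the same boundary conditions and
$\|V-\bar V\|_m+\|B-1\|_m\le\eta_0$.
\end{enumerate}
\end{theorem}

\begin{remark}[The order of the angular momentum is optimal]\label{R:SHARP}
The specific angular momentum is $L=hu_\phi=\sqrt\eps\,V_\phi$. The theorem
therefore allows values of $L$ up to a fixed multiple of $M$. In a steady
axisymmetric flow, $L$ and $E=-hu_t$ are constant along streamlines. Outside the
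horizon, the inequality $\mathbf g(u,u)<0$ implies
\[
\frac{(L-aE\sin^2\vartheta)^2}{\sin^2\vartheta}\le\frac{(E(r^2+a^2)-aL)^2}{\Xi}.
\]
At $r=4M$ this forces $|L|\le11EM$. Streamlines with larger $L$ cannot reach the
black hole.
\end{remark}

\begin{remark}[Limitations]
We neglect the self-gravity of the gas. We do not treat hot gas, variable entropy,
the endpoint $\gamma=5/3$, or dynamical stability. The uniqueness statement is
local. When $R=\infty$, it implies that the flow is axisymmetric.
\end{remark}

\subsection{Connections to prior work}
\begin{enumerate}
\item[\textbf{I)}] \textbf{Accretion}.
The spherical problem was analyzed rigorously for a large class of fluids and
static metrics by Chaverra and Sarbach \cite{CS}. Its linear stability under
potential perturbations is due to Moncrief \cite{Mo}. On Kerr, the picture of a
Bondi flow that feeds a geodesic plunge was used on physical grounds by Shapiro
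\cite{Sh}. Formal perturbative solutions were given in \cite{BP,Pa}. Simulations
for all spins, which indicate that the spin matters little for cold gas, appear in
\cite{ATSL}. Theorem~\ref{T:MAIN} confirms this picture. Apart from the linear case
\cite{PST}, we know of no earlier existence theorem with $a\ne0$.

\item[\textbf{II)}] \textbf{Smooth transonic flows}.
The Newtonian theory has mostly concerned nozzles. Kuz'min \cite{Ku} and Yuan and
He \cite{YH} treated two-dimensional perturbation problems for accelerating flows,
and Wang and Xin \cite{WaX} constructed potential flows through flat throats. Weng
and Xin obtained rotational flows for a quasi two-dimensional model \cite{WX1},
and three-dimensional irrotational and Beltrami flows in cylinders with an
external force \cite{WX2}. Three-dimensional rotational spiral flows in annular
cylinders were recently constructed in \cite{Spiral}. Our multiplier in
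Sect.\,\ref{S:LINEAR} exploits positive acceleration at the sonic surface, as in
\cite{Ku,WX1,WX2}. In relativistic terms it is a red-shift multiplier \cite{DR} for
the acoustical metric.

\item[\textbf{III)}] \textbf{The gain of a derivative}.
For the unsteady Euler equations, Luk and Speck \cite{LS} and Speck \cite{Sp}
showed that the vorticity and entropy can be propagated with one extra derivative,
by means of modified variables that satisfy good transport equations. The
relativistic version is due to Disconzi and Speck \cite{DS}. Abbrescia and Speck
\cite{AS} localized this gain to compact spacetime regions. They observed that the
boundary term in the Hodge identity cannot be absorbed on a single slice, but that
it is a perfect derivative along the moving boundary, up to controllable errors.
This is the idea on which our treatment of vorticity rests. Steady flows are not
considered in \cite{AS}.
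\end{enumerate}

\subsection{Key ideas in the proof of Theorem~\ref{T:MAIN}}
\subsubsection{The loss of a derivative}
In a fixed shell $\Sh$ around the sonic sphere, the equations are an $O(\eps)$
perturbation of the Newtonian ones. We write $V=\bar V+d\psi+w$, where $w$ carries
the vorticity. Then $\psi$ solves an equation of mixed type, which gains one
derivative less than an elliptic equation. To obtain $V\in H^m$ one needs
$dV\in H^m$. The vorticity is built from the gradients of Lagrangian labels
$\Theta$, and transport estimates give only $\Theta\in H^m$, hence $dV\in H^{m-1}$.

\subsubsection{The localized integral identity}
A modified Laplacian of $\Theta$ satisfies a transport equation without loss. To
recover $\nabla^2\Theta$ from it we need an elliptic estimate on $\Sh$. But the gas
leaves $\Sh$ supersonically through $S_{r_1}$, so no boundary condition is
available there. Following \cite{AS}, we write the Hodge identity on every shell
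$\{t<r<R\}$ and integrate in $t$. The boundary terms combine into a single integral
over $S_{r_1}$ with one derivative fewer. That integral is the outflow flux in the
ordinary transport estimate. The result is
$(r-r_1)^{1/2}\nabla^{m+1}\Theta\in L^2$. Our multiplier for $\psi$ also vanishes on
$S_{r_1}$, so it tolerates this weight and the estimates close. This step is not
needed when $R=\infty$.

\subsubsection{The plunge}
Between $r_1$ and the horizon the radius shrinks by a factor of order $\eps$, and
the Mach number becomes large. We use a form of the equations that remains
symmetric hyperbolic when the sound speed vanishes, with $-\ln r$ as time. We
compare the flow with $\mathbf T$, which is an exact pressureless solution for
every spin. Relative perturbations grow at most like $r^{-1/2}$, which explains the
hypothesis $\delta\le\delta_0\sqrt\eps$.

\subsection{Paper outline}
\begin{itemize}
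\item In Sect.\,\ref{S:FORM}, we reduce \eqref{E:EULER} to a system on $\Sh$ and
describe Bondi's solution.
\item In Sects.\,\ref{S:LINEAR} and \ref{S:NONLINEAR}, we solve the equation of
mixed type when the vorticity is given.
\item In Sect.\,\ref{S:GAIN}, we prove the integral identity and the gain of a
derivative.
\item In Sect.\,\ref{S:SHELL}, we solve the full system on $\Sh$.
\item In Sect.\,\ref{S:PLUNGE}, we continue the flow through the horizon and prove
Theorem~\ref{T:MAIN}.
\end{itemize}

\section{A three-dimensional formulation of steady flow}\label{S:FORM}
In this section, we rewrite \eqref{E:EULER} in a form that has a regular limit as
$\eps\to0$. Until Sect.\,\ref{S:PLUNGE}, $r_1\in(0,r_s)$ is arbitrary and $\eps$ is
much smaller than $r_1$.

\subsection{The reduced equations}
Set $\sa=\eps^{-1/2}\mathbf a$. Given $(V,B)$, we define a spatial vectorfield $v$
and functions $H,\varrho,\Gamma$ by
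\begin{align*}
\sg(v,\cdot)&=V+(1+\eps B)\sa, &
(1+\eps H)^2&=N^{-2}(1+\eps B)^2-\eps|v|_\sg^2,\\
\varrho&=\frac{1+\eps}{1+\eps H}\,N H^{\frac1{\gamma-1}}, &
\Gamma&=N^{-2}(1+\eps B)-\eps\,\sa(v).
\end{align*}

\begin{lemma}[The reduced equations]\label{L:RED}
On $\Sh$, steady solutions of \eqref{E:EULER} correspond through \eqref{E:VARS} to
solutions of
\begin{align}
\dive_\sg(\varrho v)&=0,\label{E:MASS}\\
\iota_v\,dV&=-\Gamma\,dB .\label{E:MOM}
\end{align}
The flow is subsonic exactly where
$\Mach^2:=\eps(1-c^2)c^{-2}h^{-2}|v|_\sg^2$ is less than $1$.
\end{lemma}

\begin{proof}
Raising the index in \eqref{E:VARS} gives $hu=\Gamma\partial_t+\sqrt\eps\,v$. The
formula for $H$ is the normalization of $u$. Since
$\sqrt{-\det\mathbf g}=N\sqrt{\det\sg}$, conservation of particles is
\eqref{E:MASS}. Next,
\[
\iota_{hu}\,d(hu_\flat)=\eps(\iota_v\,dV+\Gamma\,dB)-\eps^{3/2}(vB)\,dt .
\]
As $\Gamma>0$, equation \eqref{E:MOM} already implies $vB=0$. Finally, the squared
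acoustical length of $\partial_t$ is
$-N^2+(1-c^2)(1+\eps B)^2h^{-2}=N^2c^2(\Mach^2-1)$.
\end{proof}

For $r\ge r_1$, the quantities $\sg_{ij}-\delta_{ij}$ and $N-1$ are $O(\eps/r)$, and
$\sa=O(\eps^{3/2}r^{-2})$. These bounds persist under $r\nabla$ and are uniform in
$|a|\le M$. At $\eps=0$ we have $v=V$, $\Gamma=1$ and $H=B+1/r-|V|^2/2$, so that
\eqref{E:MASS}--\eqref{E:MOM} become the Newtonian equations.

\subsection{Bondi's solution}
\begin{lemma}[Properties of Bondi's solution]\label{L:BONDI}
There are $\Lambda>0$ and a smooth $q>0$ on $(0,\infty)$ such that, with
$\bar H=1+1/r-q^2/2$ and $\bar\varrho=\bar H^{1/(\gamma-1)}$, we have
$r^2\bar\varrho q=\Lambda$ and the following hold.
\begin{enumerate}
\item If $\bar\Mach^2=q^2/((\gamma-1)\bar H)$, then $1-\bar\Mach^2$ has the sign of
$r-r_s$ and a simple zero at $r_s$.
\item Near infinity, $r^2q$ is a smooth function of $1/r$.
\item As $r\to0$, $\bar H=O(r^{2\kappa-1})$ and
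$q=\sqrt{2/r}\,(1+O(r^{2\kappa}))$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $q=\hat q\sqrt{1+1/r}$, the equation reads $\mathcal S(r)J(\hat q)=\Lambda$, where
\[
\mathcal S(r)=r^2(1+1/r)^{\frac{\gamma+1}{2(\gamma-1)}},\qquad
J(\hat q)=\hat q\,(1-\hat q^2/2)^{\frac1{\gamma-1}} .
\]
The only critical point of $\mathcal S$ is a nondegenerate minimum at $r_s$. The only
critical point of $J$ in $(0,\sqrt2)$ is a nondegenerate maximum at the value
$\hat q_*$ where $\bar\Mach=1$. Put $\Lambda=\mathcal S(r_s)J(\hat q_*)$. By the Morse
lemma there is a smooth solution with $\hat q'<0$, which decreases from $\sqrt2$ to
$0$. Since $\bar\Mach$ is an increasing function of $\hat q$, we obtain (1). Item (2)
follows from the implicit function theorem. Item (3) follows from
$\mathcal S\sim r^{-2\kappa/(\gamma-1)}$ as $r\to0$.
\end{proof}

\subsection{The equation for the potential}
We regard $\sF^i=\sqrt{\det\sg}\,\varrho v^i$ as a function of $(x,V,B)$. The matrix
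\[
\sG^{ij}=\frac{\partial\sF^i}{\partial V_j}
=\sqrt{\det\sg}\,\varrho\Big(\sg^{ij}-\frac{\eps(1-c^2)}{c^2h^2}v^iv^j\Big)
\]
is symmetric. For $\eps=0$ and Bondi's solution it equals
$\bar\sG=\bar\varrho(I-\bar\Mach^2\omega\otimes\omega)$. We define
\begin{equation}\label{E:P}
P\psi=\dive(\bar\sG\nabla\psi)
=\frac{\bar\varrho}{r^2}\big(\alpha\,\partial_r^2\psi+\alpha_1\partial_r\psi
+\Delta_{\mathbb S^2}\psi\big),\qquad
\alpha=r^2(1-\bar\Mach^2),\quad\alpha_1=\frac{(\bar\varrho\alpha)'}{\bar\varrho}.
\end{equation}
Write $V=\bar V+U$, $U=d\psi+w$ and $B=1+b$. When $R=\infty$ we always take $w=0$
and $b=0$. Then \eqref{E:MASS} becomes
\begin{equation}\label{E:POT}
P\psi+A^{ij}\partial_i\partial_j\psi=f,
\end{equation}
where
\[
A=\sG-\bar\sG,\qquad
f=-\sG^{ij}\partial_iw_j-\partial_B\sF\cdot\nabla b-(\dive\bar\sG)\cdot w-Q(x,U,b).
\]
Here $Q+(\dive\bar\sG)\cdot U$ is the divergence of
$x\mapsto\sF(x,\bar V(x)+U,1+b)$ with $U$ and $b$ frozen. For $\eps=0$ and $b=0$, the
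function $Q$ vanishes to second order at $U=0$. Hence, for small $(U,b)$,
\[
A=O(\eps r^{-1}+|U|+|b|),\qquad
Q=O\big(\eps r^{-3}+r^{-1}(\eps|U|+|U|^2)+|b|\big),
\]
with corresponding bounds for derivatives. The Sobolev product rule
$\|Ag\|_{k,\nu}\lesssim\|A\|_{m,-3/2}\|g\|_{k,\nu}$ for $k\le m$, and the Moser
estimates, give
\begin{equation}\label{E:AQ}
\|A\|_{m,-3/2}\lesssim\eps+\|(U,b)\|_m,\qquad
\|Q\|_{m,1}\lesssim\eps+\|b\|_m+(\eps+\|U\|_m)\|U\|_m .
\end{equation}

\section{The linear equation of mixed type}\label{S:LINEAR}
In this section, we solve \eqref{E:POT} for given $A$ and $f$. The main result is
Prop.\,\ref{P:LINEAR}. No condition is imposed on $S_{r_1}$.

\subsection{The multiplier and the function spaces}
Let $\dist=r-r_1$ and $\zeta=\dist\,e^{\lambda r}$. We claim that for large $\lambda$,
\begin{equation}\label{E:POS}
\zeta'>0,\qquad
\zeta\big(\alpha_1+(j-\tfrac12)\alpha'\big)-\tfrac12\zeta'\alpha>0
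\qquad(0\le j\le m)
\end{equation}
on $[r_1,r_s]$. Near $r_s$ this holds because $\alpha\le0$ and
$\alpha_1(r_s)=\alpha'(r_s)>0$. Elsewhere $\alpha$ is negative and bounded away from
zero, while $\zeta'>\lambda\zeta$. We fix such a $\lambda$. By continuity,
\eqref{E:POS} holds on $[r_1,r_2]$ for some $r_2\in(r_s,R)$. We fix
$r_2<r_3<r_4<R$ and cut off $\zeta$ in $(r_2,r_3)$, so that it vanishes for
$r\ge r_3$.

\begin{definition}[Function spaces]
Let $k\in\{1,m\}$. The space $X^k$ consists of those $\psi$ with
$\|\nabla\psi\|_k<\infty$ such that $\psi=0$ on $S_R$ if $R<\infty$, and
$\psi/r\in L^2$ if $R=\infty$. The space $Y^k$ is the completion of
$C_c^\infty(\overline\Sh)$ in the norm
\[
[g]_k=\|g\|_{k-1,1}+\|\zeta\,\partial_r^kg\|_{L^2}.
\]
We also set
$I_j(g,\psi)=\iint\zeta\,\partial_r^j(r^2g/\bar\varrho)\,\partial_r^{j+1}\psi\,dr\,d\omega$.
\end{definition}

By dilation and mollification, $Y^k$ contains every $g$ such that
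$\|g\|_{k-1,1}<\infty$ and $\dist\,\nabla^kg$ is in $L^2$ near $\supp\zeta$. Note that
$|I_k(g,\psi)|\lesssim[g]_k\|\nabla\psi\|_k$.

\subsection{The unperturbed operator}
\begin{lemma}[Invertibility of $P$]\label{L:P}
For $g\in Y^k$ there is a unique $\psi\in X^k$ with $P\psi=g$. There are constants
$c_0,C>0$ such that
\begin{equation}\label{E:GARDING}
c_0\|\nabla\psi\|_k^2\le I_k(g,\psi)+C\|g\|_{k-1,1}^2 .
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{E:GARDING} for smooth $\psi\in X^k$.

\emph{Step 1: the subsonic region.} We multiply the equation by $\psi$ and integrate
over $r>r_s$. Since $\alpha(r_s)=0$, no boundary term appears, and
\[
\iint_{r>r_s}\bar\varrho\big(\alpha(\partial_r\psi)^2+|\nabla_{\mathbb S^2}\psi|^2\big)dr\,d\omega
=-\int_{r>r_s}g\psi\,dx .
\]
Hardy's inequality gives
$\int_{r_s}^R\psi^2dr\le4\int_{r_s}^R(r-r_s)^2(\partial_r\psi)^2dr$, and
$(r-r_s)^2\lesssim\bar\varrho\alpha$. So both sides above are
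$\lesssim\|rg\|_{L^2}^2$. The operator $P$ is uniformly elliptic on $r\ge r'$ for each
$r'>r_s$. Standard elliptic estimates, applied on dyadic shells and up to $S_R$, show
that the part of $\|\nabla\psi\|_k$ in $r\ge r_2$ is $\lesssim\|g\|_{k-1,1}$.

\emph{Step 2: radial derivatives.} Let $0\le j\le k$ and $\psi_j=\partial_r^j\psi$. By
\eqref{E:P},
\[
\partial_r^j(r^2g/\bar\varrho)=\alpha\,\partial_r^2\psi_j+(\alpha_1+j\alpha')\partial_r\psi_j
+\Delta_{\mathbb S^2}\psi_j+\sum_{i=1}^jc_{ij}(r)\psi_i
\]
with smooth $c_{ij}$. We multiply by $\zeta\partial_r\psi_j$ and integrate. As
$\zeta(r_1)=0$, the first three terms give
\[
\iint\Big\{\Big(\zeta\big(\alpha_1+(j-\tfrac12)\alpha'\big)-\tfrac12\zeta'\alpha\Big)
(\partial_r\psi_j)^2+\tfrac12\zeta'|\nabla_{\mathbb S^2}\psi_j|^2\Big\}dr\,d\omega .
\]
By \eqref{E:POS} and Step 1,
\[
c\|\nabla\psi_j\|_{L^2(r<r_2)}^2\le I_j(g,\psi)
+C\sum_{i<j}\|\nabla\psi_i\|_{L^2(r<r_2)}^2+C\|g\|_{k-1,1}^2 .
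\]
For $j<k$ we have $|I_j|\lesssim\|g\|_{k-1,1}\|\psi_{j+1}\|_{L^2(r<r_3)}$. Induction on
$j$ now bounds $\nabla\psi_j$ for all $j\le k$ by the right side of
\eqref{E:GARDING}.

\emph{Step 3: angular derivatives.} The equation expresses
$\Delta_{\mathbb S^2}\psi$ through $g$, $\psi_1$ and $\psi_2$. Elliptic estimates on
$\mathbb S^2$ and induction on the number of angular derivatives complete the proof of
\eqref{E:GARDING}.

\emph{Step 4: existence and uniqueness.} Let $g$ be a spherical harmonic of degree $l$
times $g_l(r)$, with $g_l$ smooth and of bounded support. The equation becomes
$(\bar\varrho\alpha\psi')'=l(l+1)\bar\varrho\psi+r^2g_l$. For each value of $\psi(r_s)$,
the Volterra equation
\[
\psi'(r)=\frac1{\bar\varrho\alpha}\int_{r_s}^r\big(l(l+1)\bar\varrho\psi+s^2g_l\big)ds
\]
has a solution. It is smooth because $\alpha$ has a simple zero. The homogeneous
solution with $\psi(r_s)=1$ is at least $1$ for $r\ge r_s$. If $R<\infty$, we add a
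multiple of it to achieve $\psi(R)=0$. If $R=\infty$, infinity is a regular singular
point at which solutions behave like $r^l$ or $r^{-l-1}$, and we remove the first
behavior in the same way. Finite sums of such $g$ are dense in $Y^k$, so existence and
\eqref{E:GARDING} follow. Steps 1 and 2 with $j=0$ are valid for every $\psi\in X^1$,
which gives uniqueness.
\end{proof}

\subsection{Perturbations of the principal part}
\begin{proposition}[Solvability of the linear equation]\label{P:LINEAR}
Let $A$ be symmetric with $\eta:=\|A\|_{m,-3/2}$ sufficiently small, and put
$\mathcal P=P+A^{ij}\partial_i\partial_j$.
\begin{enumerate}
\item If $k\in\{1,m\}$ and $\psi\in X^k$ is of class $H^{k+2}$ near $\supp\zeta$, then
$\|\nabla\psi\|_k\lesssim[\mathcal P\psi]_k$.
\item For $f\in Y^m$ there is a unique $\psi\in X^m$ with $\mathcal P\psi=f$, and
$\|\nabla\psi\|_m\lesssim[f]_m$.
\end{enumerate}
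\end{proposition}

\begin{proof}
(1) Write $\mathcal A\psi=A^{ij}\partial_i\partial_j\psi$. We claim that
\begin{equation}\label{E:PERT}
\|\mathcal A\psi\|_{k-1,1}\lesssim\eta\|\nabla\psi\|_k,\qquad
|I_k(\mathcal A\psi,\psi)|\lesssim\eta\|\nabla\psi\|_k^2 .
\end{equation}
The first bound is the product rule. For the second, the commutator estimate shows
that, up to an admissible error,
$I_k(\mathcal A\psi,\psi)$ equals
$\int\zeta\bar\varrho^{-1}A^{ij}\partial_i\partial_j\psi_k\,\partial_r\psi_k\,dx$. By the
symmetry of $A$,
\[
A^{ij}\partial_i\partial_j\psi_k\,\partial_r\psi_k
=\partial_i(A^{ij}\partial_j\psi_k\,\partial_r\psi_k)
-\tfrac12\partial_r(A^{ij}\partial_i\psi_k\partial_j\psi_k)
+O(\eta|\nabla\psi_k|^2)
\]
on $\supp\zeta$. We integrate by parts and use $\zeta(r_1)=0$. This proves
\eqref{E:PERT}. Inserting $g=\mathcal P\psi-\mathcal A\psi$ in \eqref{E:GARDING} gives
(1).

(2) Uniqueness follows from (1) with $k=1$. For existence, suppose first that $A$
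vanishes near $S_{r_1}$. Split $A=A_1+A_2$, with $A_1$ compactly supported in $\Sh$ and
$A_2=0$ near $\supp\zeta$. With $S_\nu$ a symmetric mollifier, put
\[
\mathcal A_\nu\psi=S_\nu g_1+A_2^{ij}\partial_i\partial_j\psi,\qquad
g_1=A_1^{ij}\partial_i\partial_jS_\nu\psi .
\]
For fixed $\nu$, this operator is bounded from $X^m$ to $Y^m$. It also satisfies
\eqref{E:PERT}, uniformly in $\nu$. Indeed, for compactly supported $g$ we have
$I_m(g,\psi)=\int g\,T\psi\,dx$, where $T$ is a differential operator of order $2m+1$
with smooth coefficients. Therefore
\[
I_m(S_\nu g_1,\psi)=I_m(g_1,S_\nu\psi)+\int g_1\,[S_\nu,T]\psi\,dx .
\]
The first term is covered by \eqref{E:PERT}. The second is
$\lesssim\|g_1\|_{H^{m-1}}\|\nabla\psi\|_m$, since $[S_\nu,T]$ has order $2m$ uniformly in
$\nu$.

Hence, for $\psi\in P^{-1}Y^m$ and $t\in[0,1]$, \eqref{E:GARDING} gives
$\|\nabla\psi\|_m\lesssim[(P+t\mathcal A_\nu)\psi]_m$, uniformly in $t$ and $\nu$. The
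method of continuity shows that $1+\mathcal A_\nu P^{-1}$ is invertible on $Y^m$. A weak
limit as $\nu\to0$ solves $\mathcal P\psi=f$.

For general $A$, it suffices by density to treat smooth $f$ of bounded support. We
extend $A$ and $f$ to the shell $r_1/2<r<R$, with $A=0$ near its inner boundary. The
previous case gives a solution $\psi$ of class $H^{m+1}$ across $S_{r_1}$. Let $\chi$ be
a cutoff equal to $1$ near $\supp\zeta$, and put
$\psi^\nu=S_\nu(\chi\psi)+(1-\chi)\psi$. By Friedrichs' commutator lemma,
$\mathcal P\psi^\nu\to f$ in $Y^m(\Sh)$. Applying (1) to $\psi^\nu$ gives the stated bound
on $\Sh$.
\end{proof}

\section{Flows with prescribed vorticity}\label{S:NONLINEAR}
In this section, we solve the nonlinear equation \eqref{E:POT} for given $(w,b)$.

\begin{definition}[The norm of the rotational part]
For $k\in\{1,m\}$ we set
\[
\langle w,b\rangle_k=\|(w,b)\|_k+\|\dist\,\nabla^{k+1}w\|_{L^2}
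+\|\dist^{1/2}\nabla^k dw\|_{L^2}+\|\dist^{1/2}\nabla^{k+1}b\|_{L^2}.
\]
A \emph{small triple} is a solution $(\psi,w,b)$ of \eqref{E:POT} with $\psi\in X^m$ and
$\eps+\|(\nabla\psi,w,b)\|_m\le\eta_1$, where $\eta_1$ is a sufficiently small constant.
A dot denotes the difference between the values of a quantity for two triples.
\end{definition}

\begin{proposition}[The problem with prescribed vorticity]\label{P:PRESCRIBED}
If $\eps+\langle w,b\rangle_m$ is small enough, then there is a unique $\psi$ such that
$(\psi,w,b)$ is a small triple, and
\begin{equation}\label{E:UHIGH}
\|U\|_m+\|U\|_{H^{m+1}(r_4<r<R)}\lesssim\eps+\langle w,b\rangle_m .
\end{equation}
Any two small triples satisfy
\begin{equation}\label{E:ULOW}
\|\dot U\|_1+\|\dot U\|_{H^2(r_4<r<R)}\lesssim\langle\dot w,\dot b\rangle_1 .
\end{equation}
The second terms on the left are omitted when $R=\infty$.
\end{proposition}

\begin{proof}
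Let $\mathcal E=\eps+\langle w,b\rangle_m$. Given $\tilde\psi\in X^m$ with
$\|\nabla\tilde\psi\|_m\le C_1\mathcal E$, we evaluate $A$ and $f$ at
$\tilde U=d\tilde\psi+w$ and define $\psi$ by Prop.\,\ref{P:LINEAR}. The function $f$
contains no derivatives of $\tilde U$. The only derivatives of order $m+1$ in
$\zeta\partial_r^mf$ fall on $w$ or $b$, and they carry the weight $\zeta\lesssim\dist$. By
\eqref{E:AQ},
\[
[f]_m\lesssim\mathcal E+(\eps+\|\tilde U\|_m)\|\tilde U\|_m .
\]
So the map $\tilde\psi\mapsto\psi$ preserves the ball if $C_1$ is large and $\mathcal E$ is
small.

For two sets of inputs of size at most $\eta_1$, with outputs $\psi$ and $\psi'$, we have
$\mathcal P\dot\psi=\dot f-\dot A^{ij}\partial_i\partial_j\psi'$. Since $m\ge5$, three
derivatives of $\psi'$ and two derivatives of $(w,b)$ are bounded pointwise.
Prop.\,\ref{P:LINEAR} with $k=1$ gives
\[
\|\nabla\dot\psi\|_1\lesssim\eta_1\|\nabla\dot{\tilde\psi}\|_1+\langle\dot w,\dot b\rangle_1 .
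\]
Thus the map is a contraction for the $X^1$ norm, in which the ball is complete. This
proves existence, uniqueness, and the bounds for the first terms in \eqref{E:UHIGH} and
\eqref{E:ULOW}.

If $R<\infty$, then on $r_3<r<R$ the operator $\mathcal P$ is uniformly elliptic with $H^m$
coefficients, and $\dist\gtrsim1$. There $f$ is controlled in $H^m$ and $\mathcal P\dot\psi$
in $H^1$. Elliptic regularity for the Dirichlet problem bounds the second terms.
\end{proof}

\section{The localized integral identity and the gain of one derivative}\label{S:GAIN}
In this section, $R<\infty$. We show that the Lagrangian labels of a small triple are one
derivative smoother than its velocity. The main result is Prop.\,\ref{P:GAIN}.

\subsection{The integral identity}
The next lemma is the steady counterpart, for gradient vectorfields, of the identities of
\cite{AS}. The radius of the inner boundary plays the part of time.

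\begin{lemma}[The localized integral identity]\label{L:ID}
Let $\mu=\mu(r)$ be smooth with $\mu(r_1)=0$, and let $\varphi\in H^2(\Sh)$ vanish near
$S_R$. Then
\begin{equation}\label{E:ID}
\int_\Sh\mu|\nabla^2\varphi|^2=\int_\Sh\mu(\Delta\varphi)^2
+\mu'(r_1)\int_{S_{r_1}}|\ang\varphi|^2
+\int_\Sh\Big\{\Big(\mu''+\frac{\mu'}r\Big)|\ang\varphi|^2
+\frac{2\mu'}r(\partial_r\varphi)^2\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is smooth. Let $\xi=\nabla\varphi$, with radial part $\xi_r$
and tangential part $\slashed\xi$. The current $\mathcal J=\xi\cdot\nabla\xi-\xi\dive\xi$
satisfies $\dive\mathcal J=|\nabla^2\varphi|^2-(\Delta\varphi)^2$. Hence, for $r_1<t<R$,
\begin{equation}\label{E:HODGE}
\int_{t<r<R}\big(|\nabla^2\varphi|^2-(\Delta\varphi)^2\big)=-\int_{S_t}\mathcal J\cdot\omega .
\end{equation}
The terms $\xi_r\partial_r\xi_r$ cancel in $\mathcal J\cdot\omega$, leaving
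\[
\mathcal J\cdot\omega=\slashed\xi\cdot\ang\xi_r-\xi_r\,\ang\cdot\slashed\xi
-\frac1r|\slashed\xi|^2-\frac2r\xi_r^2 .
\]
After an integration by parts on $S_t$, the first two terms become
$2\slashed\xi\cdot\ang\xi_r$. Since $\xi$ is curl-free, this equals
$\partial_r|\slashed\xi|^2+\frac2r|\slashed\xi|^2$. Therefore
\[
\int_{S_t}\mathcal J\cdot\omega=\frac d{dt}\int_{S_t}|\slashed\xi|^2
-\frac1t\int_{S_t}\big(|\slashed\xi|^2+2\xi_r^2\big).
\]
We multiply \eqref{E:HODGE} by $\mu'(t)$, integrate over $(r_1,R)$, and integrate the
perfect derivative by parts.
\end{proof}

\begin{lemma}[The elliptic-transport estimate]\label{L:ET}
Let $v\in C^1(\overline\Sh)$ satisfy $v\cdot\nabla r\le-c_1<0$. Suppose that the arrays
$\varphi\in H^2(\Sh)$ and $\mathcal D\in H^1(\Sh)$ satisfy
\[
|\Delta\varphi|\le|\mathcal D|+\tfrac14|\nabla^2\varphi|+\mathcal R,\qquad
|\mathcal D|+|v\cdot\nabla\mathcal D|\le C_0|\nabla^2\varphi|+\mathcal R .
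\]
Then, with a constant depending also on $c_1$, $C_0$ and $\|v\|_{C^1}$,
\[
\|\dist^{1/2}\nabla^2\varphi\|_{L^2}\lesssim\|\dist^{1/2}\mathcal R\|_{L^2}+\|\varphi\|_1
+\|\nabla\varphi\|_{L^2(S_{r_1})}+\|\varphi\|_{H^2(r_4<r<R)} .
\]
\end{lemma}

\begin{proof}
Let $\mu=\int_{r_1}^re^{\lambda t}dt$, so that $\mu'\ge\lambda\mu$. Let $\chi(r)$ equal $1$ for
$r\le r_4$ and $0$ near $R$. The vectorfield $\mu\chi^2|\mathcal D|^2v$ vanishes on
$\partial\Sh$. Integrating its divergence gives
\[
c_1\lambda\int\mu\chi^2|\mathcal D|^2\le C\int\mu\big(|\nabla^2\varphi|^2+\mathcal R^2\big),
\]
with $C$ independent of $\lambda$. Denote by $\mathcal K$ the right side of the asserted
estimate. Applying \eqref{E:ID} to $\chi\varphi$, we get
\[
\int\mu|\nabla^2\varphi|^2\le\Big(\frac3{16}+\frac{3C}{c_1\lambda}\Big)
\int\mu|\nabla^2\varphi|^2+C_\lambda\mathcal K^2 .
\]
We fix $\lambda$ large and note that $\mu$ is comparable to $\dist$.
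\end{proof}

\subsection{A modified divergence}
The next identity produces the analog of the modified entropy variable of \cite{Sp,DS}. In
it, $D$ is the Levi--Civita connection of $\sg$, which we also use to identify vectors with
one-forms.

\begin{lemma}[Transport equation for the modified divergence]\label{L:MOD}
Let $v,\xi$ be vectorfields and $\ell$ a function. Put $p=\sg(v,\xi)$,
$e=\dive_\sg v+v\ell$ and $\mathcal D=\dive_\sg\xi-\xi\ell$. Then
\begin{equation}\label{E:MOD}
v\mathcal D=\Delta_\sg p-\xi e+[\xi,v]\ell-\xi^jD^i(dv)_{ij}-v^jD^i(d\xi)_{ij}
-2D^iv^jD_i\xi_j-2\operatorname{Ric}(v,\xi).
\end{equation}
\end{lemma}

\begin{proof}
We expand $\Delta_\sg p=\xi^jD^iD_iv_j+2D^iv^jD_i\xi_j+v^jD^iD_i\xi_j$. We use
$D^iD_iv_j=D^i(dv)_{ij}+D_j\dive_\sg v+\operatorname{Ric}_{ij}v^i$ and the same formula for
$\xi$. Finally, $\xi(\dive_\sg v)=\xi e-v(\xi\ell)-[\xi,v]\ell$.
\end{proof}

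\subsection{The gain of one derivative for the labels}
For a small triple, $v$ is close to $-q\omega$ in $C^1$. So every streamline runs from $S_R$
to $S_{r_1}$.

\begin{definition}[Lagrangian labels]
The labels $\Theta=(\sigma,\tau):\Sh\to\mathbb S^2\times\mathbb R\subset\mathbb R^4$ are defined by
\[
v\sigma=0,\qquad v\tau=\Gamma,\qquad (\sigma,\tau)=(\omega,0)\ \text{ on }S_R .
\]
\end{definition}

We will use the standard transport estimate
\begin{equation}\label{E:TRANS}
\|\varphi\|_k+\|\nabla^k\varphi\|_{L^2(S_{r_1})}\lesssim\|v\varphi\|_k+\|\varphi\|_{H^k(S_R)},
\qquad k\le m .
\end{equation}
It shows that $\|\Theta\|_m\lesssim1$ for every small triple. It also holds on the smaller
shell $r_4<r<R$, and there with $k=m+1$ if $v$ is bounded in $H^{m+1}$.

\begin{proposition}[The gain of one derivative]\label{P:GAIN}
For the triples constructed in Prop.\,\ref{P:PRESCRIBED},
\begin{equation}\label{E:GAINHIGH}
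\|\Theta\|_m+\|\dist^{1/2}\nabla^{m+1}\Theta\|_{L^2}\lesssim1 .
\end{equation}
For any two small triples,
\begin{equation}\label{E:GAINLOW}
\|\dot\Theta\|_1+\|\dist^{1/2}\nabla^2\dot\Theta\|_{L^2}\lesssim\langle\dot w,\dot b\rangle_1 .
\end{equation}
\end{proposition}

\begin{proof}
We apply Lemma~\ref{L:MOD} with $\ell=\ln\varrho$, so that $e=0$ by \eqref{E:MASS}. For the
components of $\sigma$ we take $\xi=d\sigma^i$, for which $p=0$. For $\tau$ we take
$\xi=d\tau+\eps\sa$, for which $p=N^{-2}(1+\eps B)$. In both cases $d\xi$ is a given smooth
form. Let $\mathcal D$ be the resulting array. Then
\begin{equation}\label{E:DSTRUCT}
\mathcal D=\sg^{ij}\partial_i\partial_j\Theta
+\text{a smooth function of }(x,\nabla\Theta,\nabla\ell).
\end{equation}
By \eqref{E:MOD}, $v\mathcal D$ is an affine function of
$(\nabla^2\Theta,\nabla dv,\nabla^2B,\nabla e)$. Its coefficients are smooth functions of
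$(x,v,\nabla v,\nabla\ell,\nabla\Theta,B,\nabla B)$. Second derivatives of $v$ occur only
through $dv=dw+d((1+\eps B)\sa)$ and $e$.

\emph{Step 1: proof of \eqref{E:GAINHIGH}.} By \eqref{E:UHIGH}, the following quantities are
$\lesssim1$:
\begin{equation}\label{E:LIST}
\|(v,\ell,B,e)\|_m,\qquad \|(v,\ell,B)\|_{H^{m+1}(r_4<r<R)},\qquad
\|\dist^{1/2}(\nabla^mdv,\nabla^{m+1}B)\|_{L^2}.
\end{equation}
Assume for the moment that $v,\ell,B$ are smooth. We use only \eqref{E:LIST}, and not $e=0$.
Take $\varphi=\nabla^{m-1}\Theta$, and use $\nabla^{m-1}\mathcal D$ as the second array in
Lemma~\ref{L:ET}. We differentiate \eqref{E:DSTRUCT} and \eqref{E:MOD} $m-1$ times. The terms
containing $\nabla^{m+1}\Theta$ have bounded coefficients, and
$\sg^{ij}=\delta^{ij}+O(\eps)$. The terms containing $\nabla^mdv$ or $\nabla^{m+1}B$ also have
bounded coefficients, and they are controlled by \eqref{E:LIST}. All other terms involve at
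most $m$ derivatives of $\Theta,v,\ell,B,e$, and they are bounded in $L^2$ because $H^{m-2}$
is an algebra. So the hypotheses of Lemma~\ref{L:ET} hold with
$\|\dist^{1/2}\mathcal R\|_{L^2}\lesssim1$. The other three terms in its conclusion are bounded
by \eqref{E:TRANS}. This proves \eqref{E:GAINHIGH} for smooth fields.

In general, we extend $v,\ell,B$ in $H^{m+1}$ across $S_R$. We replace each Cartesian
component $g$ by $S_\nu[g((1+2\nu/r_1)\,\cdot)]$. This average samples only points at which
$\dist$ is larger, so it does not increase the weighted norms by more than a constant.
Friedrichs' commutator estimate shows that it commutes with the first-order expressions
$dv$ and $\dive_\sg v+v\ell$ up to errors bounded in $H^m$. Hence \eqref{E:LIST} holds
uniformly in $\nu$. The corresponding labels converge to $\Theta$ in $H^1$ by
\eqref{E:TRANS}, and \eqref{E:GAINHIGH} passes to the limit.

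\emph{Step 2: proof of \eqref{E:GAINLOW}.} Since $m\ge5$, both triples have $\Theta$ bounded in
$C^3$ and $(v,\ell,B)$ bounded in $C^2$. We subtract the two copies of \eqref{E:DSTRUCT} and
of \eqref{E:MOD}, in which $e=0$. The hypotheses of Lemma~\ref{L:ET} then hold for
$\varphi=\dot\Theta$ and $\dot{\mathcal D}$, with
\[
\mathcal R\lesssim\sum_{j\le1}|\nabla^j(\dot\Theta,\dot U)|+|\nabla d\dot w|
+\sum_{j\le2}|\nabla^j\dot b| .
\]
Also $\dot\Theta=0$ on $S_R$, and $v\dot\Theta$ is a linear combination of $\dot U$ and $\dot b$
with coefficients bounded in $C^2$. By \eqref{E:TRANS} and \eqref{E:ULOW},
\[
\|\dot\Theta\|_1+\|\nabla\dot\Theta\|_{L^2(S_{r_1})}+\|\dot\Theta\|_{H^2(r_4<r<R)}
\lesssim\langle\dot w,\dot b\rangle_1 .
\]
Lemma~\ref{L:ET} now gives \eqref{E:GAINLOW}.
\end{proof}

\section{Existence and uniqueness in the transonic shell}\label{S:SHELL}
In this section, we combine the previous results to solve \eqref{E:MASS}--\eqref{E:MOM} on
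$\Sh$. No relation between $\delta$ and $\eps$ is needed here.

\begin{theorem}[The transonic shell]\label{T:SHELL}
There is $\eta_0>0$ such that if $\eps+\delta$ is small enough, then
\eqref{E:MASS}--\eqref{E:MOM}, with \eqref{E:BC} or \eqref{E:BCINF}, has exactly one solution on
$\Sh$ with $\|V-\bar V\|_m+\|B-1\|_m\le\eta_0$. It satisfies
\begin{equation}\label{E:SHELL}
\|V-\bar V\|_m+\|B-1\|_m\lesssim\eps+\delta .
\end{equation}
\end{theorem}

\begin{proof}
If $R=\infty$, then \eqref{E:MOM} is trivial. The closed one-forms $V-\bar V$ with finite norm
are exactly the differentials of elements of $X^m$. The theorem is then
Prop.\,\ref{P:PRESCRIBED} with $w=0$ and $b=0$. From now on, let $R<\infty$.

\emph{Step 1: a gauge.} For a one-form $W$, put $\Pi W=W-d\varphi$, where
$\Delta\varphi=\dive W$, $\varphi=0$ on $S_R$, and $\partial_r\varphi=W_r$ on $S_{r_1}$. Then
$\Pi W$ is divergence-free and tangent to $S_{r_1}$. Also $d\Pi W=dW$ and $i^*\Pi W=i^*W$. The
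standard div-curl estimates (see for example \cite{ChS}) give
\begin{equation}\label{E:DIVCURL}
\begin{aligned}
\|\Pi W\|_k&\lesssim\|W\|_0+\|dW\|_{k-1}+\|i^*W\|_{H^{k+1}(S_R)},\\
\|\dist\,\nabla^{k+1}\Pi W\|_{L^2}&\lesssim\|\Pi W\|_k+\|\dist\,\nabla^kdW\|_{L^2}
+\|i^*W\|_{H^{k+1}(S_R)} .
\end{aligned}
\end{equation}
The second line is the sum of the local estimates near $S_R$ and on balls of radius
comparable to $\dist$.

\emph{Step 2: the iteration.} Fix a small $\eta>0$. Given $(w,b)$ with
$\langle w,b\rangle_m\le\eta$, we obtain a small triple from Prop.\,\ref{P:PRESCRIBED}. With its
labels, we use Weber's representation of the velocity to define
\begin{equation}\label{E:WEBER}
b^+=B_0(\sigma)-1,\qquad W=\sigma^*V_0+b^+d\tau,\qquad w^+=\Pi W .
\end{equation}
Then $i^*W=V_0$ and
\begin{equation}\label{E:DW}
dw^+=dW=\sigma^*dV_0+db^+\wedge d\tau .
\end{equation}
The right side contains only first derivatives of $\Theta$, and each term contains a derivative
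of $V_0$ or $B_0$. So \eqref{E:GAINHIGH} and \eqref{E:DIVCURL} give
$\langle w^+,b^+\rangle_m\lesssim\delta$. For two small triples, $i^*\dot W=0$, and
\eqref{E:GAINLOW} and \eqref{E:DIVCURL} give
\begin{equation}\label{E:CONTRACT}
\langle\dot w^+,\dot b^+\rangle_1\lesssim\delta\,\langle\dot w,\dot b\rangle_1 .
\end{equation}
For small $\delta$, the map $(w,b)\mapsto(w^+,b^+)$ preserves the ball
$\langle w,b\rangle_m\le\eta$. It is a contraction for $\langle\cdot\rangle_1$, in which this ball is
complete. Hence it has a fixed point.

At the fixed point, $B=B_0(\sigma)$ and $dV=dW$. Contracting \eqref{E:DW} with $v$, and using
$v\sigma=0$ and $v\tau=\Gamma$, we get \eqref{E:MOM}. The conditions \eqref{E:BC} hold because
$\psi=0$ on $S_R$. The bound \eqref{E:SHELL} follows from \eqref{E:UHIGH}.

\emph{Step 3: uniqueness.} Let $(V,B)$ be any solution in the stated class. Define its labels,
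and then $b^+,W,w^+$ by \eqref{E:WEBER}. Since $vB=0$, we have $B=1+b^+$. The closed two-form
$\Omega=dV-dW$ satisfies $\iota_v\Omega=0$, so it is invariant under the flow of $v$. It
vanishes on $S_R$, because $i^*\Omega=0$ and $v$ is transversal to $S_R$. Hence $\Omega=0$.

It follows that $V-\bar V-w^+=d\psi$ with $\psi\in X^m$. By \eqref{E:TRANS} and the first line of
\eqref{E:DIVCURL}, $\|w^+\|_m\lesssim\delta$. So $(\psi,w^+,b^+)$ is a small triple if $\eta_0$ is
small, and \eqref{E:WEBER} reproduces it. The estimate \eqref{E:CONTRACT} holds for all small
triples. Together with \eqref{E:ULOW}, it shows that two such solutions coincide.
\end{proof}

\section{The plunge region and the proof of the main theorem}\label{S:PLUNGE}
In this section, we continue the solution of Theorem~\ref{T:SHELL} down to $r=M/2$. We use the
Cartesian coordinates associated with Doran's $(r,\vartheta,\tilde\phi)$.

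\subsection{A symmetric hyperbolic formulation}
Let $\sk$ be the metric induced by \eqref{E:DORAN} on the level sets of $\tilde t$. Then
\[
\mathbf g^{-1}=-\mathbf T\otimes\mathbf T+\sk^{-1},\qquad
\mathbf T=\partial_{\tilde t}+X,\qquad X=-\frac{\sqrt{2Mr(r^2+a^2)}}{\Sigma}\,\partial_r .
\]
Put $\beta=\sqrt{M/r}$, so that $0<\beta\le\sqrt2$ and $a/r=(a/M)\beta^2$. The components of
$\sk$ and $X/\beta$ are smooth functions of $(\beta,a/M,\omega)$, with
\begin{equation}\label{E:EXP}
\sk_{ij}=\delta_{ij}+O(\beta^3),\qquad X=-\sqrt2\,\beta\,(1+O(\beta^4))\,\omega .
\end{equation}
We write $u=u^0\mathbf T+z$, where $z$ is spatial and $u^0=(1+|z|_\sk^2)^{1/2}$. The spatial
components of $u$ are $\mathbf u^i=u^0X^i+\sk^{ij}z_j$. Following Makino \cite{Ma} and Rendall
\cite{Re}, we replace $h$ by
\[
y=\int_1^h\frac{dh}{hc},\qquad\text{so that}\qquad
c=\sqrt{\gamma-1}\,\tanh\Big(\frac{\sqrt{\gamma-1}}2\,y\Big).
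\]
For $y>0$, the steady equations \eqref{E:EULER} are equivalent to
\begin{align}
\mathbf u\cdot\nabla y+c\,\dive_\sk\mathbf u&=0,\label{E:Y}\\
\mathbf u\cdot\nabla z_i+u^0z_j\partial_iX^j+\tfrac12(\partial_i\sk^{jl})z_jz_l
+c\,(\partial_iy+z_i\,\mathbf u\cdot\nabla y)&=0 .\label{E:Z}
\end{align}
Indeed, \eqref{E:Z} lists the spatial covariant components of the momentum equation. The time
component follows from them, because that equation is orthogonal to $u$.

\begin{lemma}[The rescaled system]\label{L:SYS}
Let $s=\ln(2r_1/r)$ and $Z=(Z_0,Z')=\beta^{-1}(y,z)$. Then \eqref{E:Y}--\eqref{E:Z} are
equivalent to a system on $\mathbb S^2$ of the form
\begin{equation}\label{E:SYS}
\mathcal A^0\partial_sZ+\mathcal A^i\ang_iZ=\mathcal F .
\end{equation}
The matrices $\mathcal A^0,\mathcal A^i$ are symmetric. They and $\mathcal F$ are smooth functions
of $(\beta,a/M,\omega,Z)$ for $0\le\beta\le\sqrt2$, and the following hold.
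\begin{enumerate}
\item At $Z=0$, $\mathcal A^0$ is positive definite, $\mathcal A^i=0$ and $\mathcal F=0$.
\item The coefficients and their derivatives in $(\omega,Z)$ differ by $O(\beta^2)$ from their
values at $\beta=0$. At $\beta=0$, \eqref{E:SYS} is the Newtonian Euler system for the velocity
$X+z$.
\item At $\beta=0$ and $Z=0$, we have $\mathcal A^0=\sqrt2\,I$ and
$\partial_Z\mathcal F=\sqrt2\,\mathcal L$, where
\[
\mathcal LZ=\big(-\kappa Z_0,\ \tfrac12Z'-\tfrac32(\omega\cdot Z')\omega\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We multiply \eqref{E:Z} by the positive matrix $\sk^{li}-z^lz^i/(u^0)^2$. Its last term becomes
\[
c\Big(\sk^{li}+\frac{z^lX^i}{u^0}\Big)\partial_iy
=c\,\frac{\partial\mathbf u^i}{\partial z_l}\,\partial_iy .
\]
This is the transpose of the coupling term in \eqref{E:Y}, so the system is symmetric. We now
substitute $(y,z)=\beta Z$, use $\partial_s\beta=\beta/2$, and divide by $\beta^2/r$. Item (1) holds
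because $X$ is radial and inward and $c(0)=0$. Item (2) follows from \eqref{E:EXP},
$u^0=1+O(\beta^2)$ and $c/\beta=\frac{\gamma-1}2Z_0+O(\beta^2)$. For (3), note that to leading
order
\[
X\cdot\nabla=\frac{\sqrt2\beta}r\,\partial_s,\qquad
\partial_iX^j=-\frac{\sqrt2\beta}r\Big(\delta_{ij}-\frac32\omega_i\omega_j\Big).
\]
The linearized equations are therefore
$\partial_sZ_0+\frac12Z_0-\frac34(\gamma-1)Z_0=0$ and
$\partial_sZ'+\frac12Z'-Z'+\frac32(\omega\cdot Z')\omega=0$.
\end{proof}

In these variables, Bondi's solution is
\[
\bar Z=\sqrt r\,\Big(2\sqrt{\bar H/(\gamma-1)},\ \big(\sqrt{2/r}-q\big)\,\omega\Big).
\]
It solves \eqref{E:SYS} with $\beta=0$, and $\bar Z=O(r^\kappa)$ by Lemma~\ref{L:BONDI}. By
Lemma~\ref{L:SYS}, there is $\eta_2>0$ such that $\mathcal A^0$ is uniformly positive for
$|Z|\le2\eta_2$. \emph{We now fix $r_1<r_s/2$ so small that $|\bar Z|\le\eta_2$ for $r\le2r_1$.}
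The equation then shows that $\partial_s\bar Z=O(r^\kappa)$ as well.

\subsection{The energy estimate in the plunge region}
\begin{proposition}[Continuation through the horizon]\label{P:PLUNGE}
Suppose that $\|Z-\bar Z\|_{H^{m-1}(\mathbb S^2)}\lesssim\eps+\delta$ at $r=2r_1$. If $\eps$ and
$\delta\eps^{-1/2}$ are small enough, then the solution of \eqref{E:SYS} with these data exists for
$M/2\le r\le2r_1$, and
\begin{equation}\label{E:PLUNGE}
\|Z-\bar Z\|_{H^{m-1}(\mathbb S^2)}\lesssim\beta\,\big(\eps^\kappa+\delta\eps^{-1/2}\big).
\end{equation}
\end{proposition}

\begin{proof}
By the local theory of symmetric hyperbolic systems \cite{Ka}, the solution continues as long as
$|Z|\le2\eta_2$ and its $H^{m-1}$ norm stays bounded. Let $\check Z=Z-\bar Z$. Let $\check Z_I$ be
its Lie derivatives of order $|I|\le m-1$ along the rotation fields, and put
\[
\mathcal E^2=\sum_I\int_{\mathbb S^2}\mathcal A^0\check Z_I\cdot\check Z_I\,d\omega
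\approx\|\check Z\|^2_{H^{m-1}(\mathbb S^2)} .
\]
We make the bootstrap assumption $\mathcal E\le\eta_3\beta$, where $\eta_3$ is so small that this
implies $|\check Z|\le\eta_2/2$.

Set $\mathcal W=\beta^2+r^\kappa+\mathcal E$. By Lemma~\ref{L:SYS}, $\mathcal A^0-\sqrt2\,I$ and
$\mathcal A^i$ are $O(\mathcal W)$ in $H^{m-1}$, and $\partial_s\mathcal A^0=O(\mathcal W)$ pointwise.
Also, $\bar Z$ solves \eqref{E:SYS} up to an error $O(\beta^2r^\kappa)$ in $H^{m-1}$. Hence
\[
\mathcal A^0\partial_s\check Z+\mathcal A^i\ang_i\check Z=\sqrt2\,\mathcal L\check Z
+O_{H^{m-1}}(\mathcal W\mathcal E+\beta^2r^\kappa).
\]
In particular, $\|\partial_s\check Z\|_{H^{m-2}}\lesssim\mathcal E+\beta^2r^\kappa$. The Lie derivatives
commute with $\mathcal L$. Their commutators with the left side are
$O(\mathcal W\mathcal E+\beta^2r^\kappa)$ in $L^2$. So each $\check Z_I$ satisfies the same equation,
with an error of this size in $L^2$. The largest eigenvalue of the symmetric matrix $\mathcal L$ is
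$1/2$, and the energy identity gives
\[
\frac{d\mathcal E}{ds}\le\Big(\frac12+C\mathcal W\Big)\mathcal E+C\beta^2r^\kappa .
\]
The functions $\beta$ and $r^\kappa$ are bounded exponentials in $s$, so
$\int\mathcal W\,ds\lesssim1$, uniformly in $\eps$. We use Gronwall's inequality, together with
$\beta^2=\eps/r$ and $\kappa<1/2$, to obtain
\[
\mathcal E\lesssim r^{-1/2}\Big(\eps+\delta+\eps\int_r^{2r_1}t^{\kappa-3/2}dt\Big)
\lesssim r^{-1/2}\big(\delta+\eps\,r^{\kappa-1/2}\big)
\lesssim\beta\,\big(\delta\eps^{-1/2}+\eps^\kappa\big).
\]
In the last step we used $r\ge\eps/2$. This improves the bootstrap assumption and proves
\eqref{E:PLUNGE}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:MAIN}}
Let $(V,B)$ be the solution of Theorem~\ref{T:SHELL}, with $r_1$ as fixed above. On
$r_1\le r\le2r_1$, \eqref{E:CHANGE} and \eqref{E:VARS} give
\[
z=\sqrt\eps\,\big(V+\sqrt{2/r}\,dr+O(\eps)\big),\qquad
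y=\sqrt\eps\,\big(2\sqrt{H/(\gamma-1)}+O(\eps)\big),
\]
and we may take $\tilde\phi-\phi=O(\eps^{3/2})$ there. By \eqref{E:SHELL} and the trace theorem, the
hypothesis of Prop.\,\ref{P:PLUNGE} holds. The resulting solution agrees with the given one on
$r_1\le r\le2r_1$, by uniqueness for \eqref{E:SYS}. Since $c(0)=0$, equation \eqref{E:Y} preserves the
positivity of $y$, so $n>0$. We thus have a steady solution of \eqref{E:EULER} on $M/2\le r\le R$. It
is of class $C^{m-3}$, by Sobolev embedding and \eqref{E:SYS}.

By \eqref{E:SHELL}, $\Mach^2=\bar\Mach^2+O(\eps+\delta)$ in $C^1(\overline\Sh)$. Lemmas~\ref{L:RED} and
\ref{L:BONDI} then give item (1) for $r\ge r_1$. For $r\le r_1$, the positivity of $\mathcal A^0$ means
that the hypersurfaces of constant $r$ are acoustically spacelike. The vectorfield $\partial_t$ is
tangent to them, so the flow is supersonic there.

The accretion rate is
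$-(1+\eps)^{-1}n_\infty\sqrt\eps\int_{S_{2r_1}}\sF\cdot\omega$, and
$\sqrt\eps=M^2\eps^{-3/2}$. With \eqref{E:SHELL}, this proves item (2). Item (3) follows from
$z=\beta Z'$, \eqref{E:PLUNGE}, and $\beta r^\kappa\lesssim\eps^\kappa$.

Finally, a second solution as in item (4) agrees with ours on $\Sh$, by Theorem~\ref{T:SHELL}. The
agreement propagates to $r=M/2$ by the uniqueness of $C^1$ solutions of \eqref{E:SYS}. \hfill$\qed$

\end{document}
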